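\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{example}[theorem]{Example}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cV}{\mathcal V}
\DeclareMathOperator{\size}{Size}
\DeclareMathOperator{\aff}{Aff}
\DeclareMathOperator{\Tr}{Tr}

\title{Depth-Three Circuits of Subexponential Size for All Linear Codes and Low-Degree Varieties}
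\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Now that Lecomte and Ramakrishnan (arXiv'26) have ruled out Majority, the natural candidates for strong depth-three lower bounds are mostly algebraic. We show that many of these also have unexpectedly small circuits. \emph{Every} binary linear code of length $n$ is recognized by an OR-AND-OR circuit of size
\[
2^{\,n/2^{\Omega(\sqrt{\log n})}},
\]
and so is the solution set of every system of constant-degree equations over $\F_2$. This is far below the size $2^{n/\log\log n}$ that arises in Valiant's depth reduction. In contrast, circuits that recognize a random code of rate one half by parity checks need size $2^{\Omega(n)}$.

As consequences, we obtain depth-three circuits of size $2^{O(n(\log\log n)^2/\log n)}$ for the determinant over $\F_2$ and for the inverse trace function. Inverse trace attains the best known depth-three lower bound, due to Li and Zhong (arXiv'26), whose subexponential circuits for it have depth eight. The construction has two parts:
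\begin{enumerate}
\item \emph{Fewer equations.} Modulus amplification replaces $2^\ell-1$ equations over $\F_2$ by one congruence modulo $2^\ell$, and multiplies the degree only by $\ell$.
\item \emph{Checking all equations together.} Once one quotient per congruence is guessed, what remains is an identity between integer vectors. We certify it by a Gram matrix, at a cost that is only logarithmic in the number of equations.
\end{enumerate}
Our circuits have bottom fan-in $n^{1-o(1)}$, so they do not exclude strong lower bounds for these functions at bottom fan-in $n^{\epsilon}$.
\end{abstract}

\newpage
\section{Introduction}

Lower bounds for constant-depth circuits began with Ajtai \cite{Ajt83} and Furst, Saxe, and Sipser \cite{FSS84}. At depth three, H{\aa}stad's bound of $2^{\Omega(\sqrt n)}$ for Parity \cite{Has86} stood for forty years, with improvements only to the constant \cite{PPZ99,PPSZ05}. This year OpenAI \cite{OAI26} proved a bound of $2^{\omega(\sqrt n)}$ for an explicit function. Following an improvement by Chukhin, Li and Zhong \cite{LZ26} raised it to $2^{\Omega(\sqrt{n\log n})}$. The bounds that would have consequences for general circuits are much larger, and we do not know which familiar functions satisfy them.

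Upper bounds tell us where not to look. Lecomte and Ramakrishnan \cite{LR26} computed Majority in size $2^{O(\sqrt n)}$. Their CNFs compare pairs of blocks of variables instead of fixing the contribution of each block. Gurumukhani, Kleber, Paturi, Rosin, Saks, and Talebanfard \cite{GKPRST26} determined the complexity of Majority at bottom fan-in three, and argued for finding the true depth-three complexity of other basic operations. We take up this question for linear and polynomial equations. Here too, comparing pairs of local computations is more powerful than fixing each of them. For linear codes it makes the difference between exponential and subexponential size.

\paragraph*{Valiant's threshold.}
We write $S_3(f)$ for the least number of gates in an OR-AND-OR circuit for $f$. As in \cite{GKPRST26}, $\size_3^k(f)$ is the least number of $k$-CNFs whose disjunction is $f$. By Valiant's depth reduction \cite{Val77}, a function with circuits of linear size and logarithmic depth has $S_3(f)\le 2^{O(n/\log\log n)}$. A standard goal is therefore an explicit $f$ with
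\begin{equation}\label{eq:goal}
S_3(f)\ge 2^{\omega(n/\log\log n)}.
\end{equation}
The reduction gives bottom fan-in $n^\epsilon$ for any fixed $\epsilon>0$, so it would also suffice to prove \eqref{eq:goal} for circuits of that fan-in. See \cite{GKW21} for related reductions.

\paragraph*{Linear codes.}
Paturi, Pudl\'ak, Saks, and Zane \cite{PPSZ05} proved their lower bound for membership in a code. The obvious circuit for a linear code with $r$ parity checks splits the variables into blocks and guesses the contribution of each block to each check. It has size $2^{O(\sqrt{rn})}$, which is exponential when $r=\Theta(n)$. We know of no earlier subexponential bound that holds for all codes.

There is a good reason to expect that none exists. If each CNF is itself a system of short parity checks, then a small circuit exists only when the dual code lies in a slightly larger space spanned by sparse vectors. Excluding this is a form of matrix rigidity \cite{Val77,PP06}, and random matrices are rigid. For general CNFs even the non-explicit question is unclear.

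\begin{problem}\label{prob:codes}
Does some family of binary linear codes, explicit or not, satisfy \eqref{eq:goal}?
\end{problem}

The top gate matters here. A linear code trivially has AND-OR-AND circuits of size $2^{O(\sqrt n)}$, but a lower bound for OR-AND-OR circuits alone is enough for Valiant's argument.

\paragraph*{Other algebraic candidates.}
Impagliazzo, Paturi, and Zane \cite{IPZ01} showed that almost all quadratic polynomials need size $2^{n-o(n)}$ at every fixed bottom fan-in. Without a bound on the fan-in, a single polynomial of constant degree $D$ has circuits of size $2^{O(n^{D/(D+1)})}$ \cite{GW20}. This does not help with a system of $\Theta(n)$ polynomials, because the guesses for the different equations add up.

The lower bound of \cite{LZ26} holds in particular for the \emph{inverse trace} $x\mapsto\Tr(1/x)$ on $\F_{2^n}$, where $n$ is a power of two and $1/0=0$. Li and Zhong give subexponential circuits for this function at depth eight, and leave open whether a smaller depth suffices.

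\begin{problem}\label{prob:inverse}
Does inverse trace have depth-three circuits of size $2^{o(n)}$?
\end{problem}

\subsection{Our Results}

A \emph{variety of degree $D$} is the set of common zeros in $\F_2^n$ of any number of polynomials of degree at most $D$. We identify a set with its indicator function. Logarithms are to base two.

\begin{theorem}[Circuits for varieties]\label{thm:main}
Let $n\ge2$ and $D\ge1$, and put
\[
L=\frac{n\log n}{2^{\sqrt{(\log n)/(3D)}}}.
\]
Every variety of degree $D$ in $\F_2^n$ is recognized by an OR-AND-OR circuit of size $2^{O(L)}$ and bottom fan-in $O(L)$. The implied constants are absolute.
\end{theorem}

The case $D=1$ answers Problem~\ref{prob:codes} in the negative.

\begin{corollary}\label{cor:codes}
Every binary linear code $C$ of length $n$ has $S_3(C)\le 2^{n/2^{\Omega(\sqrt{\log n})}}$.
\end{corollary}

Theorem~\ref{thm:main} also applies to functions of high degree, provided that a short guess reduces them to equations of low degree. This answers Problem~\ref{prob:inverse} in the affirmative.

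\begin{theorem}[Traces and determinants]\label{thm:algebra}
Let $n$ be sufficiently large.
\begin{enumerate}
\item Let $n=vN$, where $N$ is a power of two, and write the elements of $E=\F_{2^N}$ in any basis over $\F_2$. Let $A,B\in E[X_1,\ldots,X_v]$ have total degree at most $\delta\ge1$. Define $f(x)=\Tr_{E/\F_2}(A(x)/B(x))$, with $f(x)=0$ when $B(x)=0$. Then
\[
S_3(f)\le 2^{O(\delta n(\log\log n)^2/\log n)}.
\]
In particular, inverse trace satisfies this bound with $\delta=1$.
\item Let $n=N^2$. The determinant of $N\times N$ matrices over $\F_2$ satisfies
\[
S_3(\det)\le 2^{O(n(\log\log n)^2/\log n)}.
\]
\end{enumerate}
\end{theorem}

Thus \eqref{eq:goal} fails for all linear codes, for all varieties of constant degree, for inverse trace, and for the determinant. Section~\ref{sec:applications} has two further applications. One is a depth reduction for layered circuits in which XOR gates are free. The other is a bound of $2^{O(n^{3/4}\log n)}$ for Majority with arbitrary weights.

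Although a linear code is defined by parity checks, the CNFs in Corollary~\ref{cor:codes} cannot be systems of parity checks. Let $\aff^k(C)$ be the least number of affine subspaces whose union is $C$, where each subspace must be defined by equations involving at most $k$ variables apiece.

\begin{theorem}[Parity checks are far from optimal]\label{thm:gap}
\leavevmode
\begin{enumerate}
\item For even $n$, the kernel $C$ of a uniformly random $n/2\times n$ matrix over $\F_2$ has $\aff^{n/50}(C)\ge2^{n/4}$ with probability $1-o(1)$.
\item Fix $0<\epsilon<1$. For every sufficiently large power of two $n$ and $k=\lfloor n^\epsilon\rfloor$, there is a linear code $C$ of length $n$ with
\[
\aff^k(C)\ge 2^{n/4}
\qquad\text{and}\qquad
\size_3^k(C)\le 2^{n/2^{\Omega(\sqrt{\log n})}}.
\]
\end{enumerate}
\end{theorem}

The second part concerns Valiant's bottom fan-in $n^\epsilon$, but only for specially chosen codes. We do not obtain that fan-in for all codes, or for the functions in Theorem~\ref{thm:algebra}.

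\subsection{Our Techniques}

\paragraph*{Sums of local functions.}
A polynomial of low degree is a sum of a few functions, each of which reads a small fraction of the variables. The usual circuit guesses every summand \cite{GW20}. For $r$ equations with $T$ summands each, it guesses $rT$ bits. When $r=\Theta(n)$, we cannot afford even one bit per equation.

\paragraph*{Gram matrices.}
Suppose first that the equations hold over the integers. Together they say that $T$ locally computed vectors add up to a given vector $c$. The squared distance between their sum and $c$ is a sum of inner products, and each inner product involves at most two of the vectors. We guess these inner products. There are about $T^2$ of them, regardless of the number of equations.

This use of the Euclidean norm goes back to Behrend \cite{Beh46}. It underlies the number-on-the-forehead protocol of Chandra, Furst, and Lipton \cite{CFL83} for testing an integer sum; see also \cite{LS21}.

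\paragraph*{Modulus amplification.}
To turn an equation over $\F_2$ into an integer equation, we must guess a quotient. This takes $\log T$ bits, which is still too much. We therefore first replace each polynomial by an integer polynomial that agrees with it modulo $2^\ell$. This is the modulus amplification of Toda, Yao, and Beigel and Tarui \cite{Tod91,Yao90,BT94}. The sum of $2^\ell-1$ such polynomials counts the violated equations exactly, so one quotient serves for all of them.

The number of quotients falls by a factor of about $2^\ell$. Meanwhile the degree grows by a factor of $\ell$, and for $D=1$ we need $T=2^{O(\ell^2)}$ summands if each is to read a $2^{-\ell}$ fraction of the variables. We can afford the Gram matrix up to $\ell=\Theta(\sqrt{\log n})$.

\paragraph*{Related constructions.}
Both ingredients are classical, and our contribution is their combination and its consequences for depth-three circuits. The closest earlier results we know are multiparty protocols whose cost falls exponentially with the number of players \cite{Gro94}, including one for testing whether vectors over $\F_2$ sum to zero \cite{ACFN15}. There each player sees almost the whole input, whereas a clause in our circuits sees a vanishing fraction of it. Lubetzky and Stav \cite{LS09} showed that non-linear index codes can beat linear ones on specially constructed instances. Alman and Williams \cite{AW17} used low-degree approximation to show that the Walsh--Hadamard matrix is not rigid. Our construction applies to rigid matrices as well.

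\section{Circuits and Varieties}

We count all AND and OR gates. Input literals are free, and a bottom gate may feed several CNFs.

\begin{definition}[Views and tests]
A \emph{view} is a set of input variables. Let $\cV$ be an indexed family of views. A \emph{$\cV$-test} is a conjunction of conditions, each of which depends only on the variables in $V\cup W$ for some $V,W\in\cV$.
\end{definition}

\begin{fact}\label{fact:tests}
Suppose that $\cV$ consists of $T$ views of size at most $k/2$, and that $f$ is a disjunction of $R$ many $\cV$-tests. Then $f$ has an OR-AND-OR circuit with top fan-in $R$, bottom fan-in at most $k$, and at most $1+R+T^22^k$ gates.
\end{fact}

\begin{proof}
For each pair $V,W$ and each assignment to $V\cup W$, build the clause that excludes this assignment. There are at most $T^22^k$ such clauses, and every $\cV$-test is the conjunction of some of them.
\end{proof}

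We also use the inequalities
\begin{equation}\label{eq:closure}
S_3(f\vee g)\le S_3(f)+S_3(g),
\qquad
\size_3^k(f\wedge g)\le\size_3^k(f)\cdot\size_3^k(g).
\end{equation}
The first follows by merging the top gates, and the second by distributivity.

\begin{fact}\label{fact:few}
Every variety of degree $D$ in $\F_2^n$ is the common zero set of $n+1$ polynomials of degree at most $D$.
\end{fact}

\begin{proof}
Take $n+1$ independent uniformly random linear combinations of the defining polynomials. They vanish on the variety. At any point outside it, they all vanish with probability $2^{-n-1}$. A union bound over these points finishes the proof.
\end{proof}

\section{Tests for Sums of Integer Vectors}

In this section we certify the sum of several locally computed vectors without guessing the vectors themselves. Inner products are taken over the integers.

\begin{lemma}\label{lem:gram}
Let $\cV$ be a family of $T$ views, and let $g\ge1$ and $M\ge2$ be integers. For each $V\in\cV$, let
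\[
a_V:\{0,1\}^n\to\{0,\ldots,M-1\}^g
\]
depend only on the variables in $V$. Then, for every $c\in\Z^g$, the set
\[
X_c=\Bigl\{x:\sum_{V\in\cV}a_V(x)=c\Bigr\}
\]
is a union of at most $(gM^2)^{T^2}$ many $\cV$-tests.
\end{lemma}

\begin{proof}
Let $\Gamma(x)$ be the $T\times T$ matrix with entries $\langle a_V(x),a_W(x)\rangle$. Each entry is an integer between $0$ and $g(M-1)^2$, so at most $(gM^2)^{T^2}$ matrices occur.

For each matrix $\Gamma$ that equals $\Gamma(x)$ for some $x\in X_c$, define the test $F_\Gamma$ on an input $y$ by
\begin{align}
\langle a_V(y),a_W(y)\rangle&=\Gamma_{VW} &&(V,W\in\cV),\label{eq:gram1}\\
\langle a_V(y),c\rangle&=\sum_{W\in\cV}\Gamma_{VW} &&(V\in\cV).\label{eq:gram2}
\end{align}
Since $c$ and $\Gamma$ are fixed, this is a $\cV$-test. Every $x\in X_c$ passes $F_{\Gamma(x)}$.

Conversely, suppose that $y$ passes $F_\Gamma$. Put $z=\sum_Va_V(y)$ and $\gamma=\sum_{V,W}\Gamma_{VW}$. Summing \eqref{eq:gram1} gives $\langle z,z\rangle=\gamma$, and summing \eqref{eq:gram2} gives $\langle z,c\rangle=\gamma$. We also have $\langle c,c\rangle=\gamma$, because $\Gamma=\Gamma(x)$ for some $x\in X_c$. Hence
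\[
\|z-c\|^2=\gamma-2\gamma+\gamma=0,
\]
and $y\in X_c$.
\end{proof}

\begin{example}
Let $A$ be a zero-one matrix with $n$ columns and at most $n$ rows. Use $\lceil n^{1/3}\rceil$ disjoint views of nearly equal size, and let $a_V(x)$ be the contribution of $V$ to $Ax$. Lemma~\ref{lem:gram} and Fact~\ref{fact:tests} give circuits of size $2^{O(n^{2/3}\log n)}$ for the \emph{integer} system $Ax=c$.
\end{example}

To handle $Ax\equiv0\pmod2$ in this way, we would need a disjunction over all even vectors $c$. The next section avoids that cost.

\section{Reducing the Number of Equations}

\begin{notation}
For a polynomial $P$ over $\F_2$ and $x\in\{0,1\}^n$, we regard the value $P(x)$ as the integer $0$ or $1$. Sums of such values are taken over the integers.
\end{notation}

The following form of modulus amplification is standard. We include its short proof.

\begin{lemma}\label{lem:amplify}
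Let $P\in\F_2[x_1,\ldots,x_n]$ have degree at most $D$, and let $\ell\ge1$. There is a polynomial $Q\in\Z[x_1,\ldots,x_n]$ of degree at most $\ell D$ such that
\[
Q(x)\equiv P(x)\pmod{2^\ell}\qquad\text{for all }x\in\{0,1\}^n.
\]
\end{lemma}

\begin{proof}
Let $\mu_1,\ldots,\mu_t$ be the monomials of $P$, including the constant monomial if it occurs. On $\{0,1\}^n$ we have the integer identity $1-2P(x)=\prod_i(1-2\mu_i(x))$. Expanding the product gives
\[
P(x)=\sum_{\emptyset\ne I\subseteq[t]}(-2)^{|I|-1}\prod_{i\in I}\mu_i(x).
\]
The terms with $|I|>\ell$ are divisible by $2^\ell$. Let $Q$ be the sum of the remaining terms.
\end{proof}

\begin{lemma}\label{lem:group}
Let $P_1,\ldots,P_r$ be polynomials of degree at most $D$ over $\F_2$. Let $\ell\ge1$ and $g=\lceil r/(2^\ell-1)\rceil$. There are integer polynomials $R_1,\ldots,R_g$ of degree at most $\ell D$ such that
\[
\sum_{j=1}^rP_j(x)=\sum_{i=1}^g\bigl(R_i(x)\bmod 2^\ell\bigr)
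\qquad\text{for all }x\in\{0,1\}^n,
\]
where residues are taken in $\{0,\ldots,2^\ell-1\}$.
\end{lemma}

\begin{proof}
Divide $[r]$ into groups $J_1,\ldots,J_g$ of size at most $2^\ell-1$. Let $Q_j$ be the polynomial that Lemma~\ref{lem:amplify} gives for $P_j$, and put $R_i=\sum_{j\in J_i}Q_j$. Then $R_i(x)$ is congruent to $\sum_{j\in J_i}P_j(x)$ modulo $2^\ell$. This sum lies between $0$ and $2^\ell-1$, so it equals the residue of $R_i(x)$.
\end{proof}

\section{Main Theorem}

We first prove a tradeoff between top and bottom fan-in. It holds for every symmetric function of the polynomials, and not only for the condition that all of them vanish.

\begin{theorem}[General tradeoff]\label{thm:tradeoff}
Let $r,D,\ell,q$ be positive integers, and let $P_1,\ldots,P_r\in\F_2[x_1,\ldots,x_n]$ have degree at most $D$. Suppose that the Boolean function $f(x)$ is determined by the integer $\sum_jP_j(x)$. Put
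\[
g=\left\lceil\frac r{2^\ell-1}\right\rceil,
\qquad
T=\binom{q\ell D}{\ell D}\le(eq)^{\ell D},
\]
and
\[
s=g(\ell+\log T)+T^2(2\ell+\log g),
\qquad
k=\frac{2n}q+2\ell D.
\]
Then $f$ has an OR-AND-OR circuit with top fan-in at most $2^s$, bottom fan-in at most $k$, and at most $1+2^s+T^22^k$ gates.
\end{theorem}

\begin{proof}
\emph{Views.}
Divide the variables into $q\ell D$ blocks, each of size at most $\lceil n/(q\ell D)\rceil$. Some blocks may be empty. For each choice of $\ell D$ blocks, take their union as a view. This gives a family $\cV$ of $T$ views, each of size at most $n/q+\ell D=k/2$. Every set of at most $\ell D$ variables lies in some view.

\smallskip\noindent
\emph{Local vectors.}
Let $R_1,\ldots,R_g$ be given by Lemma~\ref{lem:group}. Assign each monomial of $R_i$ to one view that contains its variables. This writes $R_i=\sum_VR_{i,V}$, where $R_{i,V}$ is an integer polynomial in the variables of $V$. Define
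\[
a_V(x)=\bigl(R_{i,V}(x)\bmod2^\ell\bigr)_{i=1}^g,
\qquad
c(x)=\sum_{V\in\cV}a_V(x).
\]
The $i$th coordinate of $c(x)$ is congruent to $R_i(x)$ modulo $2^\ell$. By Lemma~\ref{lem:group}, the vector $c(x)$ determines $\sum_jP_j(x)$, and hence $f(x)$. Thus $f^{-1}(1)$ is a union of sets of the form $X_c=\{x:c(x)=c\}$.

\smallskip\noindent
\emph{Cost.}
Each coordinate of $c(x)$ lies in $\{0,\ldots,T2^\ell-1\}$, so at most $(T2^\ell)^g$ of the sets $X_c$ are nonempty. By Lemma~\ref{lem:gram} with $M=2^\ell$, each is a union of at most $(g4^\ell)^{T^2}$ many $\cV$-tests. The total number of tests is at most $2^s$. Now apply Fact~\ref{fact:tests}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

Put $u=\sqrt{(\log n)/(3D)}$, so that $L=2^{-u}n\log n$. If $u<2$, then $L\ge n/4$, and a single CNF of width $n$ suffices. Assume that $u\ge2$.

By Fact~\ref{fact:few}, the variety is defined by $r=n+1$ polynomials $P_j$ of degree at most $D$. A point $x$ belongs to it exactly when $\sum_jP_j(x)=0$. Apply Theorem~\ref{thm:tradeoff} with
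\[
\ell=\lfloor u\rfloor-1\ge1,\qquad q=2^\ell.
\]
Since $\log e<2$, we have
\[
\log T\le D\ell(\ell+2)\le Du^2=\tfrac13\log n.
\]
Hence $T^2\le n^{2/3}$. Since $3\ell D\le D\ell(\ell+2)$, we also have $\ell\le\ell D\le\frac19\log n$. In particular, $n2^{-\ell}\ge n^{8/9}$.

The number of groups satisfies $g\le 2(n+1)2^{-\ell}+1=O(n2^{-\ell})$. Therefore
\begin{align*}
s&\le g\log n+O(n^{2/3}\log n)=O(n2^{-\ell}\log n),\\
k&\le 2n2^{-\ell}+\log n=O(n2^{-\ell}).
\end{align*}
Finally, $\ell>u-2$ gives $2^{-\ell}<4\cdot2^{-u}$. Thus $s$, $k$, and $\log T$ are all $O(L)$, which proves the theorem. \qed

\begin{remark}\label{rem:other}
Two other choices of parameters are useful for linear codes. If the code has $r\le n$ checks, then $\ell=1$ and $q=\lceil n^{1/3}\rceil$ give size $2^{O((r+n^{2/3})\log n)}$. For an arbitrary code and large $n$, the choice $\ell=\lceil2\log\log n\rceil$ and $q=\lfloor n^{1/(3\ell)}/e\rfloor$ gives size $2^{O(n/\log n)}$ with bottom fan-in $n^{1-\Omega(1/\log\log n)}$.
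\end{remark}

\section{Applications}\label{sec:applications}

Throughout this section, $n$ is sufficiently large and
\[
D^*=\frac{\log n}{12(\log\log n)^2}.
\]

\begin{lemma}\label{lem:witness}
If $f^{-1}(1)$ is a union of at most $2^w$ varieties of degree at most $D^*$, then $S_3(f)\le2^{w+O(n/\log n)}$.
\end{lemma}

\begin{proof}
For $1\le D\le D^*$, we have $\sqrt{(\log n)/(3D)}\ge2\log\log n$. Hence $L\le n/\log n$ in Theorem~\ref{thm:main}. Take the disjunction using \eqref{eq:closure}.
\end{proof}

\subsection{Traces of rational functions}

We reduce division in a large field to division in a subfield by taking norms, as in the inversion method of Itoh and Tsujii \cite{IT88}.

\begin{proof}[Proof of Theorem~\ref{thm:algebra}, part 1]
If $\delta>D^*$, the claim follows from the trivial bound $S_3(f)\le2^{O(n)}$. Otherwise, let $t$ be the largest power of two with $t\le\min\{N,D^*/\delta\}$. Then $t$ divides $N$, so $E$ has a subfield $K$ with $2^{N/t}$ elements. Let $\sigma(z)=z^{|K|}$, which generates the Galois group of $E$ over $K$. Define
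\[
\beta(x)=\prod_{i=0}^{t-1}\sigma^i(B(x)),
\qquad
\alpha(x)=\Tr_{E/K}\Bigl(A(x)\prod_{i=1}^{t-1}\sigma^i(B(x))\Bigr).
\]
Both values lie in $K$, and $\beta(x)=0$ exactly when $B(x)=0$. When $B(x)\ne0$, the $K$-linearity of $\Tr_{E/K}$ gives
\[
\alpha(x)=\Tr_{E/K}\bigl(\beta(x)A(x)/B(x)\bigr)=\beta(x)\Tr_{E/K}\bigl(A(x)/B(x)\bigr).
\]
In this case $f(x)=\Tr_{K/\F_2}(\alpha(x)/\beta(x))$. Thus the pair $(\alpha(x),\beta(x))$ always determines $f(x)$.

Multiplication in $E$ is $\F_2$-bilinear, so the coordinates of $A(x)$ and $B(x)$ have degree at most $\delta$ in the input bits. The maps $\sigma$ and $\Tr_{E/K}$ are $\F_2$-linear. Hence the coordinates of $\alpha(x)$ and $\beta(x)$ have degree at most $t\delta\le D^*$.

Each level set of $(\alpha,\beta)$ is therefore a variety of degree at most $D^*$. There are at most $2^{2N/t}$ level sets, and $2N/t\le\max\{2,4\delta n/D^*\}$. Lemma~\ref{lem:witness} completes the proof.
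\end{proof}

\subsection{The determinant}

We certify invertibility by a Krylov sequence, as in Wiedemann's algorithm \cite{Wie86}, and guess only every $t$th vector of the sequence. Such checkpoints also appear in the certificates of Dumas, Kaltofen, and Thom\'e \cite{DKT15}.

\begin{lemma}\label{lem:precondition}
For $N\ge2$, there is a family $\mathcal B$ of at most $2N^3$ invertible $N\times N$ matrices over $\F_2$ with the following property. For every invertible $A$, some product $AB$ with $B\in\mathcal B$ has an irreducible characteristic polynomial.
\end{lemma}

\begin{proof}
There are at least $2^N/(2N)$ monic irreducible polynomials of degree $N$ over $\F_2$. The matrices with a given one of these as characteristic polynomial form a conjugacy class of $\mathrm{GL}_N(\F_2)$, with centralizer of order $2^N-1$. Thus at least a $1/(2N)$ fraction of the invertible matrices have an irreducible characteristic polynomial.

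Choose $2N^3$ invertible matrices independently and uniformly. For a fixed invertible $A$, all of them fail with probability at most $e^{-N^2}$. There are fewer than $2^{N^2}$ choices of $A$, so a union bound applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:algebra}, part 2]
Fix a nonzero vector $z_0\in\F_2^N$. For a matrix $M$, put $h_i=z_0^{\mathsf T}M^iz_0$ for $1\le i\le2N-1$. The Hankel matrix of this sequence factors as
\[
H=(h_{i+j+1})_{0\le i,j<N}=UMV,
\]
where $U$ has rows $z_0^{\mathsf T}M^i$ and $V$ has columns $M^jz_0$. If $H$ is invertible, then so is $M$. Conversely, suppose that $M$ has an irreducible characteristic polynomial. Then $M$ is invertible, and every nonzero vector is cyclic for both $M$ and $M^{\mathsf T}$. Hence $U$, $V$, and $H$ are invertible.

Let $t=\lfloor D^*\rfloor$ and $J=\lfloor(2N-1)/t\rfloor$. A \emph{witness} consists of a matrix $B\in\mathcal B$, vectors $z_1,\ldots,z_J\in\F_2^N$, and bits $h_1,\ldots,h_{2N-1}$ whose Hankel matrix is invertible. For a fixed witness, consider the following equations in the entries of $A$:
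\begin{align*}
(AB)^tz_{j-1}&=z_j &&(1\le j\le J),\\
z_0^{\mathsf T}(AB)^iz_j&=h_{jt+i} &&(0\le i<t,\ \ 0\le j\le J,\ \ 1\le jt+i\le 2N-1).
\end{align*}
They define a variety of degree at most $t$. They imply that $h_i=z_0^{\mathsf T}(AB)^iz_0$ for all $i$, so every solution $A$ is invertible. By Lemma~\ref{lem:precondition} and the first paragraph, every invertible $A$ solves the equations for some witness. A witness is described by at most $2n/t+O(N)$ bits. Now apply Lemma~\ref{lem:witness}.
\end{proof}

\subsection{Depth reduction with free XOR gates}

\begin{definition}
A \emph{layered circuit with $M$ multiplications} has $M$ two-input AND gates, arranged in any number of layers. Each input of a gate is an $\F_2$-affine function of the variables and of the gates in the preceding layer. The output is an affine function of the variables and of all the gates.
\end{definition}

There is no limit on the depth or on the number of XOR gates. For $M=O(n)$, the next bound matches the size in Valiant's reduction.

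\begin{corollary}
If $f$ has a layered circuit with $M$ multiplications, then
\[
S_3(f)\le 2^{O(M/\log\log n+n/\log n)}.
\]
\end{corollary}

\begin{proof}
Let $h=\lfloor\log D^*\rfloor=\Theta(\log\log n)$. For some residue class modulo $h$, the layers with index in that class contain at most $M/h$ gates in total. Guess the values of these gates, and substitute the guesses wherever the gates are used. The degree at most doubles in each layer, so every gate now computes a polynomial of degree at most $2^h\le D^*$ in the variables.

Require that each guessed gate computes its guessed value and that the output is one. These equations define a variety of degree at most $D^*$. By induction on the layers, they hold exactly when all guesses are correct and $f(x)=1$. Apply Lemma~\ref{lem:witness} with $w=M/h$.
\end{proof}

\subsection{Weighted Majority}

The last application uses only Lemma~\ref{lem:gram}.

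\begin{proposition}
Every linear threshold function $f$ on $n$ variables has $S_3(f)\le2^{O(n^{3/4}\log n)}$.
\end{proposition}

\begin{proof}
By \cite{MTT61}, we may write $f$ as the indicator of $\sum_iw_ix_i\ge\theta$, with integer coefficients satisfying $\sum_i|w_i|+|\theta|<2^B$ for some $B=O(n\log n)$. After negating variables, we may assume that all $w_i\ge0$. Divide the variables into $m=\lceil n^{1/4}\rceil$ views of nearly equal size, and put $w_V(x)=\sum_{i\in V}w_ix_i$.

Let $f(x)=1$ and $\Delta=\sum_Vw_V(x)-\theta$. If $\Delta<2m$, put $j=0$. Otherwise, choose $j$ with $m2^j\le\Delta<m2^{j+1}$. In both cases the integer $b=\sum_V\lfloor w_V(x)/2^j\rfloor$ satisfies
\[
\theta\le2^jb<\theta+m2^{j+1}.
\]
Thus at most $2m(B+1)$ pairs $(j,b)$ occur. For each of them, $f$ accepts every $y$ with $\sum_V\lfloor w_V(y)/2^j\rfloor=b$.

Fix such a pair. Let $h=\lceil n^{1/4}\log n\rceil$ and $g=\lceil B/h\rceil=O(n^{3/4})$. Let $a_V(y)$ be the vector of the $g$ digits of $\lfloor w_V(y)/2^j\rfloor$ in base $2^h$. The vector $c=\sum_Va_V(y)$ determines the sum of these $m$ integers. When that sum is $b$, the vector $c$ is determined by the $g$ carries of the addition, each of which lies in $\{0,\ldots,m-1\}$. Hence the inputs with sum $b$ form a union of at most $m^g$ sets $X_c$.

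By Lemma~\ref{lem:gram}, $f$ is a disjunction of at most
\[
2m(B+1)\,m^g\,(g4^h)^{m^2}=2^{O(n^{3/4}\log n)}
\]
tests. The views have size $O(n^{3/4})$, so Fact~\ref{fact:tests} gives the claim.
\end{proof}

\section{Lower Bounds for Restricted Tests}

Our CNFs are non-linear and wide. We now show that parity checks cannot replace them, and that some growth of the width is necessary.

\subsection{Parity checks}

The next lemma is the usual counting argument for rigidity, applied to block-diagonal matrices.

\begin{lemma}\label{lem:rigid}
Let $b$ be an even divisor of $n$. Suppose that the number $\Lambda$ of vectors of weight at most $k$ in $\F_2^n$ satisfies $\log\Lambda\le b/7$. Let $H$ be block diagonal, with $n/b$ independent uniformly random blocks of dimensions $b/2\times b$. Then $\aff^k(\ker H)\ge2^{n/4}$ with probability at least $1-2^{-bn/56}$.
\end{lemma}

\begin{proof}
At most $\Lambda^{3n/4}\le2^{3bn/28}$ subspaces $W$ of dimension at most $3n/4$ are spanned by vectors of weight at most $k$. Fix one of them, and let $W_i$ consist of its vectors supported in the $i$th block. Since $\sum_i\dim W_i\le\dim W$, the probability that $W$ contains every row of $H$ is
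\[
\prod_i2^{-(b/2)(b-\dim W_i)}\le2^{-bn/8}.
\]
With probability at least $1-2^{-bn/56}$, no such $W$ contains every row. Assume that this holds.

Consider a nonempty affine subspace of $\ker H$ defined by equations on at most $k$ variables each. Its direction space lies in $\ker H$, so the span of its coefficient vectors contains the rows of $H$. That span must have dimension greater than $3n/4$. The affine subspace therefore has fewer than $2^{n/4}$ points, while $|\ker H|\ge2^{n/2}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
For the first part, take $b=n$ and $k=n/50$ in Lemma~\ref{lem:rigid}. Its hypothesis holds because the binary entropy of $1/50$ is less than $0.1415<1/7$.

For the second part, let $b$ be the least power of two with $b\ge7k\log(n+1)$. Then $b$ divides $n$ for large $n$, and $\Lambda\le(n+1)^k\le2^{b/7}$. Lemma~\ref{lem:rigid} gives a product $C$ of $n/b$ codes of length $b$ with $\aff^k(C)\ge2^{n/4}$.

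Apply Theorem~\ref{thm:main} to each factor. Its bottom fan-in and the logarithm of its top fan-in are both
\[
O\bigl(2^{-\sqrt{(\log b)/3}}\,b\log b\bigr)=b/2^{\Omega(\sqrt{\log n})}.
\]
Since $b=O(k\log n)$, this is at most $k$ for large $n$. Taking the conjunction of the $n/b$ factors by \eqref{eq:closure} gives $\log\size_3^k(C)\le n/2^{\Omega(\sqrt{\log n})}$.
\end{proof}

A parity check on $k$ variables takes $2^{k-1}$ clauses. By the first part, a circuit for a random code of rate one half therefore has size $2^{\Omega(n)}$ if its CNFs are obtained by writing out parity checks, whatever their widths.

\subsection{Narrow clauses}

We use the following theorem of Li and Zhong \cite{LZ26}. For each $\eta>0$, there is a constant $C_\eta$ such that the solution set of every $k$-CNF on $n$ variables is a disjoint union of at most $2^{\eta n}$ pieces. Each piece is determined by $k$ and a list of at most $2^{C_\eta k}\log(n+1)$ points of $\{0,1\}^n$. The next argument combines this with a union bound, as in \cite{IPZ01}.

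\begin{proposition}\label{prop:narrow}
There is a constant $c>0$ such that, for even $n$ and $k=\lfloor c\log n\rfloor$, the kernel $C$ of a uniformly random $n/2\times n$ matrix has $\size_3^k(C)\ge2^{n/4}$ with probability $1-o(1)$.
\end{proposition}

\begin{proof}
Take $\eta=1/8$ and $c=1/(2C_\eta)$. There are $2^{O(n^{3/2}\log n)}$ possible pieces. A piece with more than $2^{n/8}$ points contains more than $n/8$ linearly independent vectors, so it lies in $C$ with probability at most $2^{-n^2/16}$. With probability $1-o(1)$, no such piece lies in $C$. Then every $k$-CNF that accepts only codewords has at most $2^{n/4}$ solutions, while $|C|\ge2^{n/2}$.
\end{proof}

\section{Conclusions}

A function that satisfies \eqref{eq:goal} cannot be a linear code, or a union of $2^{O(n/\log\log n)}$ varieties of degree at most $D^*$. The main question we leave open is how far the bottom fan-in can be reduced. By Proposition~\ref{prop:narrow} and Remark~\ref{rem:other}, the fan-in at which every linear code has circuits of size $2^{o(n)}$ lies between $\Omega(\log n)$ and $n^{1-\Omega(1/\log\log n)}$. A construction with fan-in $n^\epsilon$ and size $2^{O(n/\log\log n)}$ would rule out linear codes for this form of Valiant's argument altogether.

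It is also open whether every linear code has circuits of size $2^{n^{1-\epsilon}}$ for some fixed $\epsilon>0$. We obtain such a bound for integer systems and for codes of small redundancy. In general, our method stops when the Gram matrix becomes more expensive to guess than the input. For the same reason, it gives nothing for polynomials of degree $\log n$ or more.

Our circuits for traces rely on subfields. They say nothing about inverse trace in extensions of prime degree, or about the Legendre symbol modulo a prime, and these remain candidates for \eqref{eq:goal}. Finally, the exact constants for Majority sought in \cite{GKPRST26} are not settled by this work.

\section*{AI disclosure}
The results and the text of this paper were produced by an AI system. The proofs have not been refereed or formally verified.

\end{document}
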